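\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\VN}{\operatorname{VN}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\sca}[1]{\langle#1\rangle}

\begin{document}

\title{Dilatable maps and the matricial Matsaev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the analogue of Arveson's dilation theorem on classical and tracial
non-commutative $L^p$-spaces, $1<p<\infty$, $p\neq 2$: commuting operators
dilate to invertible isometries of an $L^p$-space if and only if they satisfy
the corresponding Matsaev inequality for polynomials with matrix coefficients.
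For Markov maps on a finite von Neumann algebra, we show that the complete
form of this inequality, for a single $p\neq 2$, is equivalent to the existence
of a Connes embeddable absolute dilation, and hence implies the inequality for
all $p$. In particular, the approximately quantum factorisable channels are
characterised by norm inequalities on one Schatten class. We exhibit absolutely
dilatable Schur multipliers, and self-adjoint Fourier multipliers on a
residually finite group, for which the inequality fails.
\end{abstract}

\maketitle

\section{Introduction}\label{s_intro}

Isometric dilations of positive contractions on $L^p$-spaces were constructed
by M. Akcoglu and L. Sucheston in \cite{as}. Their main use is transference.
If a contraction $T$ has such a dilation, then $\|P(T)\|\leq\|P(S)\|$ for every
polynomial $P$, where $S$ is the shift on $\ell^p(\bb Z)$ \cite{crw,peller}.
This is Matsaev's inequality; it was conjectured for all contractions, and
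disproved for $p=4$ by S. Drury \cite{drury}. On non-commutative $L^p$-spaces,
M. Junge and C. Le Merdy \cite{jlm} showed that even complete positivity does
not guarantee a dilation. The available examples come mostly from absolute
dilations, that is, from trace preserving automorphisms of a larger von Neumann
algebra, and C. Arhancet \cite{arh} used these to prove a non-commutative Matsaev
inequality for classes of Schur and Fourier multipliers.

Absolute dilatability is equivalent to factorisability in the sense of
C. Anantharaman-Delaroche \cite{ade}, by a theorem of U. Haagerup and M. Musat
\cite{hm1}. It was described for measurable Schur multipliers by C. Duquet and
C. Le Merdy \cite{dlem}, and for bimodule maps on $\cl B(H)$ by
A. Chatzinikolaou, I. G. Todorov and L. Turowska \cite{ctt}. The latter authors
also singled out the \emph{approximately quantum} maps, whose ancilla is Connes
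embeddable; by \cite{hm2,jnvwy}, these form a proper subclass. These descriptions
replace the existence of a dilation by the existence of a suitable unitary in
an auxiliary algebra. On Hilbert space there is a criterion of a different
kind, which involves only the given operators. By W. Arveson's theorem
\cite{arv}, a commuting tuple has a unitary dilation precisely when it satisfies
von Neumann's inequality for polynomials with matrix coefficients.

The main result of this paper, Theorem \ref{th_main}, is that the same criterion
is valid on $L^p$. Commuting operators on a classical $L^p$-space dilate to
invertible isometries of a classical $L^p$-space if and only if
\begin{equation}\label{eq_intro}
\Big\|\sum_n A_n\otimes T^n\Big\|\leq \Big\|\sum_n A_n\otimes S^n\Big\|
\end{equation}
for all scalar matrices $A_n$, the norms being computed on $\ell^p$-direct sums.
The same holds on the $L^p$-space of any semi-finite von Neumann algebra, when
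the shifts act on sequences with values in a non-commutative $L^p$-space. If
this space is the Schatten class $\cl S_p$, the dilation acts on the $L^p$-space
of an algebra with Kirchberg's QWEP.

The closest earlier result is G. Pisier's factorisation theorem for
$p$-completely bounded maps \cite{pis}, which builds on work of R. Hernandez
\cite{her}; see also \cite{alm}. It turns (\ref{eq_intro}) into a dilation on a
\emph{quotient of a subspace} of an $L^p$-space. For $p=2$ this is again a Hilbert
space. For $p\neq2$, such spaces form a much larger class, to which the structure
theory of isometries does not apply. Our key step, Lemma \ref{l_rigid}, removes
both the subspace and the quotient. It states that two arbitrary maps, one between
$L^p$-spaces and the other between their duals, which do not increase norms and
preserve the duality, are automatically linear. Its proof borrows from
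F. Yeadon's description of linear isometries \cite{yea} the use of the equality
case in Clarkson's inequality.

In Section \ref{s_markov}, we apply this to Markov maps on a finite von Neumann
algebra. We show that the complete form of (\ref{eq_intro}), with coefficients in
$\cl S_p$ for one $p\neq 2$, is equivalent to the existence of an approximately
quantum absolute dilation (Theorem \ref{th_markov}). Thus the inequality that
absolute dilations were designed to prove holds for exactly one level of the
hierarchy of \cite{ctt}, and its validity does not depend on $p\neq2$. For a
channel on a matrix algebra, polynomials of degree one suffice. In Section
\ref{s_groups}, we use the recent work of V. Alekseev, J. Liu and A. Thom
\cite{alt,thom} to show that the inequality can fail for a self-adjoint semigroup
of Fourier multipliers, and that on group von Neumann algebras no bound on the
degree suffices. Matrix coefficients are essential to our arguments, and we make
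no claim about the scalar Matsaev inequality.

\section{A characterisation of dilatability}\label{s_char}

We first fix notation and recall the facts about non-commutative $L^p$-spaces
that will be needed; see \cite{px} for background. Throughout, $1<p<\infty$ and
$1/p+1/q=1$. For a von Neumann algebra $\cl N$, we denote by $L^p(\cl N)$ its
Haagerup $L^p$-space, identified with the usual tracial space if $\cl N$ is
semi-finite. We write $\cl S_p=L^p(\cl B(\ell^2))$. The space $L^p(\cl N)$ is
uniformly convex, and its dual is $L^q(\cl N)$ under the pairing
$\sca{a,b}=\tr(ab)$. If $a=v|a|$ is the polar decomposition of
$a\in L^p(\cl N)$, let
$$a^\sharp=|a|^{p-1}v^*.$$
This is the unique element of $L^q(\cl N)$ with $\sca{a,a^\sharp}=\|a\|^p$ and
$\|a^\sharp\|=\|a\|^{p-1}$, and $a\mapsto a^\sharp$ is a bijection onto
$L^q(\cl N)$. We write $a\perp b$ if $a^*b=ab^*=0$. Note that $a\perp b$ if and
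only if $a^\sharp\perp b^\sharp$, and that in this case
$(a+b)^\sharp=a^\sharp+b^\sharp$.

If $p<2$, Clarkson's inequality states that
\begin{equation}\label{eq_clark}
\|a+b\|^p+\|a-b\|^p\leq 2\big(\|a\|^p+\|b\|^p\big), \qquad a,b\in L^p(\cl N).
\end{equation}
Equality holds if and only if $a\perp b$ \cite[Theorem A.1]{rx}.

By a theorem of Y. Raynaud \cite{ray}, every Banach space ultrapower of
$L^p(\cl N)$ is isometric to $L^p(\tilde{\cl N})$, where $\tilde{\cl N}$ is a von
Neumann algebra that contains the C*-ultrapower of $\cl N$ as a weak* dense
subalgebra. Hence $\tilde{\cl N}$ is abelian if $\cl N$ is abelian, and has the
QWEP if $\cl N$ is injective (see \cite{oz}).

Fix $d\in\bb N$ and $r\in\bb N\cup\{\infty\}$. For $n\in\bb Z_+^d$, let
$|n|=n_1+\dots+n_d$. A \emph{matrix polynomial} is a finite sum
$P(z)=\sum_{n\in\bb Z^d_+}A_nz^n$, where the $A_n$ are scalar $m\times m$
matrices for some $m$. If $T=(T_1,\dots,T_d)$ is a commuting tuple of bounded
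operators on a Banach space $X$, set $T^n=T_1^{n_1}\cdots T_d^{n_d}$ and
$$P(T)=\sum_n A_n\otimes T^n:\ell^p_m(X)\to\ell^p_m(X).$$
For a Banach space $Y$, let $\|P\|_{p,Y}=\|P(S)\|$, where $S$ is the tuple of
coordinate shifts on $\ell^p(\bb Z^d;Y)$, so that $(S^nf)(v)=f(v-n)$. We say
that $T$ satisfies the \emph{matricial Matsaev inequality of order $r$ relative
to $Y$} if
\begin{equation}\label{eq_M}
\|P(T)\|\leq\|P\|_{p,Y}\quad\text{for all matrix polynomials $P$ of degree at most $r$}.
\end{equation}
A \emph{dilation of order $r$} of $T$ on a Banach space $Z$ consists of commuting
invertible isometries $U_1,\dots,U_d$ of $Z$ and linear contractions $J:X\to Z$
and $Q:Z\to X$, such that
$$T^n=QU^nJ,\qquad n\in\bb Z^d_+,\ |n|\leq r.$$
In both definitions, we omit the order when $r=\infty$.

The proof of Theorem \ref{th_main} rests on two lemmas. The first is a version
of the separation argument of \cite{her,pis}. We prove it in the form we need,
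in which no quotient is taken and the maps obtained are not asserted to be linear.

\begin{lemma}\label{l_sep}
Let $X$ and $Y$ be Banach spaces, and let $T$ be a commuting tuple on $X$ that
satisfies (\ref{eq_M}). Let $W=\ell^p(\bb Z^d\times\bb N;Y)$. There exist an
ultrapower $Z$ of $W$ and maps $j:X\to Z$ and $k:X^*\to Z^*$ such that, for all
$x\in X$ and $\xi\in X^*$,
$$\|j(x)\|\leq\|x\|,\qquad\|k(\xi)\|\leq\|\xi\|,\qquad
\sca{U^nj(x),k(\xi)}=\sca{T^nx,\xi}\quad(|n|\leq r).$$
Here $U_i$ is the ultrapower of the shift $S_i$ in the $i$-th coordinate of
$\bb Z^d$.
\end{lemma}

\begin{proof}
Fix $x_1,\dots,x_m\in X$, $\xi_1,\dots,\xi_m\in X^*$ and a finite set
$F\subseteq\{n\in\bb Z^d_+:|n|\leq r\}$. Let
$\Gamma\subseteq\bb C^{F\times m\times m}\times\bb R^m\times\bb R^m$ consist of
the triples $(c,s,t)$ for which there exist $w_l\in W$ and $\eta_i\in W^*$ with
$$c_{n,i,l}=\sca{S^nw_l,\eta_i},\qquad\|w_l\|^p\leq s_l,\qquad\|\eta_i\|^q\leq t_i$$
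for all $n\in F$ and $i,l\leq m$. Replacing $(w_l,\eta_i)$ by
$(\kappa^{1/p}w_l,\kappa^{1/q}\eta_i)$ shows that $\kappa\Gamma\subseteq\Gamma$ for
$\kappa>0$. Since $W\oplus_pW$ is isometric to $W$ in a way compatible with the
shifts, $\Gamma$ is closed under addition. Thus $\Gamma$ is a convex cone. We
claim that its closure contains
$$\gamma=\big((\sca{T^nx_l,\xi_i})_{n,i,l},\ (\|x_l\|^p)_l,\ (\|\xi_i\|^q)_i\big).$$

If not, there exists a functional
$$L(c,s,t)=\sum_l\lambda_ls_l+\sum_i\mu_it_i-\re\sum_{n,i,l}a_{n,i,l}c_{n,i,l}$$
that is non-negative on $\Gamma$ and negative at $\gamma$. Since
$(0,s,t)\in\Gamma$ whenever $s,t\geq0$, the numbers $\lambda_l$ and $\mu_i$ are
non-negative. After increasing them slightly, we may assume that they are
positive. Set
$$\alpha_l=(p\lambda_l)^{1/p},\qquad\beta_i=(q\mu_i)^{1/q},\qquad
P(z)=\sum_{n\in F}\Big(\frac{a_{n,i,l}}{\beta_i\alpha_l}\Big)_{i,l}z^n.$$
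The non-negativity of $L$ on $\Gamma$, applied to the vectors $w_l/\alpha_l$ and
$\eta_i/\beta_i$, gives
$$\re\sca{P(S)w,\eta}\leq\frac{\|w\|^p}{p}+\frac{\|\eta\|^q}{q},
\qquad w\in\ell^p_m(W),\ \eta\in\ell^q_m(W^*).$$
Taking unit vectors, we obtain $\|P\|_{p,Y}\leq1$, and so $\|P(T)\|\leq1$. By
Young's inequality,
$$\re\big\langle P(T)(\alpha_lx_l)_l,(\beta_i\xi_i)_i\big\rangle
\leq\sum_l\lambda_l\|x_l\|^p+\sum_i\mu_i\|\xi_i\|^q.$$
This says that $L(\gamma)\geq0$, a contradiction. The claim is proved.

Now consider the directed set of all quadruples $\iota=(E,E',F,\epsilon)$, where
$E\subseteq X$ and $E'\subseteq X^*$ are finite sets of equal size, $F$ is as
above and $0<\epsilon<1$. The claim provides $w_\iota(x)\in W$ for $x\in E$, and
$\eta_\iota(\xi)\in W^*$ for $\xi\in E'$, such that
$$\|w_\iota(x)\|\leq\|x\|+\epsilon,\qquad\|\eta_\iota(\xi)\|\leq\|\xi\|+\epsilon,$$
$$|\sca{S^nw_\iota(x),\eta_\iota(\xi)}-\sca{T^nx,\xi}|\leq\epsilon,\qquad n\in F.$$
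Extend $w_\iota$ and $\eta_\iota$ by zero, and let $Z$ be the ultrapower of $W$
along an ultrafilter refining the order filter. The class $j(x)$ of
$(w_\iota(x))_\iota$, and the functional $k(\xi)$ defined by
$(\eta_\iota(\xi))_\iota$, have the required properties.
\end{proof}

\begin{lemma}\label{l_rigid}
Let $p\neq2$, let $\cl M$ be a von Neumann algebra with a normal semi-finite
faithful trace $\tau$, and let $\cl N$ be any von Neumann algebra. Suppose that
$j:L^p(\cl M)\to L^p(\cl N)$ and $k:L^q(\cl M)\to L^q(\cl N)$ are maps such that
$$\|j(x)\|\leq\|x\|,\qquad\|k(y)\|\leq\|y\|,\qquad\sca{j(x),k(y)}=\sca{x,y}$$
for all $x\in L^p(\cl M)$ and $y\in L^q(\cl M)$. The following hold:
\begin{itemize}
\item[(i)] $j$ and $k$ are linear isometries.
\item[(ii)] Assume that $\tau(1)=1$. Let $j(1)=wb$ be the polar decomposition,
let $s=w^*w$, and let $\cl R=\{a\in s\cl Ns:ab=ba\}$. There exists a unital
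Jordan *-homomorphism $\rho:\cl M\to\cl R$ such that
$$j(x)=w\rho(x)b\quad\text{and}\quad k(x)=b^{p-1}\rho(x)w^*,\qquad x\in\cl M.$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) We proceed in four steps.

\smallskip
\noindent{\it Step 1: homogeneity and continuity.}
For $x\in L^p(\cl M)$, we have
$$\|x\|^p=\sca{j(x),k(x^\sharp)}\leq\|j(x)\|\,\|k(x^\sharp)\|\leq\|x\|^p.$$
It follows that $j$ and $k$ preserve norms, and that
\begin{equation}\label{eq_sharp}
k(x^\sharp)=j(x)^\sharp.
\end{equation}
Call $a\in L^p(\cl N)$ a \emph{lift} of $x$ if $\sca{a,k(y)}=\sca{x,y}$ for all
$y$. Linear combinations of lifts are lifts of the corresponding linear
combinations. Taking $y=x^\sharp$, we see that every lift $a$ of $x$ satisfies
$\|a\|\geq\|x\|$. By strict convexity, equality holds only for $a=j(x)$. In
particular, $j(\lambda x)=\lambda j(x)$ for $\lambda\in\bb C$.

If $x_i\to x$, then $\|j(x_i)\|\to\|j(x)\|$ and
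$\sca{j(x_i),j(x)^\sharp}=\sca{x_i,x^\sharp}\to\|j(x)\|^p$. By uniform convexity,
$j(x_i)\to j(x)$. Thus $j$ is homogeneous and continuous and, by symmetry, so
is $k$.

\smallskip
\noindent{\it Step 2: orthogonal additivity.}
We claim that
\begin{equation}\label{eq_orth}
x\perp x'\ \Longrightarrow\ j(x)\perp j(x')\ \text{ and }\ j(x+x')=j(x)+j(x'),
\end{equation}
and that the same holds for $k$. The claim is symmetric in $j$ and $k$, so in
this step we may assume that $p<2$. Let $x\perp x'$. Since $j(x)\pm j(x')$ is a
lift of $x\pm x'$, inequality (\ref{eq_clark}) gives
\begin{align*}
2\big(\|x\|^p+\|x'\|^p\big)&=\|x+x'\|^p+\|x-x'\|^p\\
&\leq\|j(x)+j(x')\|^p+\|j(x)-j(x')\|^p\leq2\big(\|x\|^p+\|x'\|^p\big).
\end{align*}
Equality in the second inequality means that $j(x)\perp j(x')$. Equality in the
first shows that the lift $j(x)+j(x')$ has norm $\|x+x'\|$, and so equals
$j(x+x')$. The assertion for $k$ follows from (\ref{eq_sharp}) and the
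properties of the map $a\mapsto a^\sharp$.

\smallskip
\noindent{\it Step 3: the values on unitaries.}
Let $e\in\cl M$ be a projection of finite trace, and set $\cl A=e\cl Me$ and
$b=|j(e)|$. Let $u=\sum_iz_ie_i$ be a unitary of $\cl A$ with finite spectrum,
the $e_i$ being its spectral projections. By (\ref{eq_orth}),
$j(u)=\sum_iz_ij(e_i)$ and $j(e)=\sum_ij(e_i)$ are orthogonal sums. Therefore
\begin{equation}\label{eq_mod}
j(u)^*j(u)=b^2\quad\text{and}\quad j(u)j(u)^*=j(e)j(e)^*.
\end{equation}
By the continuity of $j$, and of the product from
$L^p(\cl N)\times L^p(\cl N)$ to $L^{p/2}(\cl N)$, these identities hold for every
unitary $u\in\cl A$. Hence $j(u)=\pi(u)b$, where $\pi(u)\in\cl N$ is a partial
isometry whose initial projection is the support of $b$. Since $u^\sharp=u^*$,
identity (\ref{eq_sharp}) gives $k(u^*)=b^{p-1}\pi(u)^*$. So, for unitaries
$u,v\in\cl A$,
$$\tau(uv^*)=\sca{j(u),k(v^*)}=\tr\big(\pi(u)b^p\pi(v)^*\big).$$
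It follows that, for all scalars $c_i$ and unitaries $u_i\in\cl A$,
$$\Big\|\sum_ic_i\pi(u_i)b^{p/2}\Big\|_2=\Big\|\sum_ic_iu_i\Big\|_2 .$$
In particular, $\sum_ic_iu_i=0$ implies that $\sum_ic_i\pi(u_i)=0$. Every
contraction of $\cl A$ is a linear combination of four unitaries with
coefficients of modulus $1/2$. Thus $\pi$ extends to a bounded linear map
$\pi:\cl A\to\cl N$.

\smallskip
\noindent{\it Step 4: linearity.}
We show that
\begin{equation}\label{eq_lin}
j(x)=\pi(x)b\quad\text{and}\quad k(x^*)=b^{p-1}\pi(x)^*,\qquad x\in\cl A.
\end{equation}
This is known when $x$ is unitary. Let $u\in\cl A$ be a unitary and $f\in\cl A$
a projection. Then $uf\perp u(e-f)$, so Steps 1 and 2 give
$$2j(uf)=j(u)+j(u(2f-e)),$$
and similarly for $k$. As $u(2f-e)$ is unitary, (\ref{eq_lin}) holds for $x=uf$.
By Steps 1 and 2 again, it holds for $x=u\sum_it_if_i$, where the $f_i$ are
mutually orthogonal projections and $t_i\geq0$. Since $\cl A$ is finite, each of
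its elements has the form $u|x|$ with $u$ unitary, so these sums are norm dense
in $\cl A$. By continuity, (\ref{eq_lin}) follows.

Thus $j$ and $k$ are linear on every corner $e\cl Me$ with $\tau(e)<\infty$.
These corners form an increasing net of subspaces whose union is dense in
$L^p(\cl M)$ and in $L^q(\cl M)$. Since $j$ and $k$ are continuous, they are
linear.

\smallskip
(ii) Take $e=1$ above, and set $\rho(x)=w^*\pi(x)$. Let $u$ be a unitary. By
(\ref{eq_mod}), $\pi(u)$ has initial projection $s$ and final projection $ww^*$,
and $\pi(u)b^2\pi(u)^*=wb^2w^*$. Hence $\pi(u)=w\rho(u)$, and $\rho(u)$ is a
unitary of $s\cl Ns$ that commutes with $b$. So $\rho$ is a bounded linear map
into $\cl R$, with $\rho(1)=s$, which sends unitaries to unitaries. For
$h=h^*\in\cl M$, expand the identity $\rho(e^{ith})^*\rho(e^{ith})=s$ in powers
of $t$. The first order term gives $\rho(h)^*=\rho(h)$, and the second order term
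then gives $\rho(h^2)=\rho(h)^2$. Thus $\rho$ is a Jordan *-homomorphism, and the
stated formulas follow from (\ref{eq_lin}).
\end{proof}

\begin{theorem}\label{th_main}
Let $1<p<\infty$, $p\neq2$, and $r\in\bb N\cup\{\infty\}$. Let $\cl M$ be a
semi-finite von Neumann algebra, and let $Y=L^p(\cl N)$ for some von Neumann
algebra $\cl N$. The following are equivalent, for a commuting tuple
$T=(T_1,\dots,T_d)$ of bounded operators on $L^p(\cl M)$:
\begin{itemize}
\item[(i)] $T$ satisfies the matricial Matsaev inequality of order $r$ relative
to $Y$;
\item[(ii)] $T$ has a dilation of order $r$ on a non-commutative $L^p$-space
that is an ultrapower of $\ell^p(Y)$;
\item[(iii)] $T$ has a dilation of order $r$ on a quotient of a subspace of a
Banach space that is finitely representable in $\ell^p(Y)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) Let $Z$, $U$, $j$ and $k$ be provided by Lemma
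\ref{l_sep}, with $X=L^p(\cl M)$. By Raynaud's theorem, $Z=L^p(\tilde{\cl N})$ for
some von Neumann algebra $\tilde{\cl N}$. The case $n=0$ of Lemma \ref{l_sep}
shows that $j$ and $k$ satisfy the hypotheses of Lemma \ref{l_rigid}, so they are
linear contractions. Set $J=j$ and $Q=k^*$. For $|n|\leq r$, we have
$$\sca{QU^nJx,y}=\sca{U^nj(x),k(y)}=\sca{T^nx,y},\qquad
x\in L^p(\cl M),\ y\in L^q(\cl M).$$

(ii)$\Rightarrow$(iii) is clear.

(iii)$\Rightarrow$(i) This is the usual transference argument \cite{crw}. Let
$(U,J,Q)$ be a dilation on a space $Z$ as in (iii), and let $P$ have degree at
most $r$. Clearly, $\|P(T)\|\leq\|P(U)\|$. For $\zeta\in\ell^p_m(Z)$ and a cube
$B\subseteq\bb Z^d$, let $f(v)=1_B(v)U^{-v}\zeta$, where $U^{-v}$ acts
coordinatewise. Then $(P(S)f)(v)=U^{-v}P(U)\zeta$ whenever $v-n\in B$ for all $n$
in the support of $P$. The proportion of such $v$ in $B$ tends to one as $B$
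grows, and hence $\|P(U)\|\leq\|P\|_{p,Z}$. Finally, the quantity $\|P\|_{p,Y}$
can be computed on finitely supported functions. It is therefore not increased
when $Y$ is replaced by $\ell^p(Y)$, by a space finitely representable in $Y$, or
by a quotient of $Y$. So $\|P\|_{p,Z}\leq\|P\|_{p,Y}$.
\end{proof}

The three natural choices of the coefficient space give the following.

\begin{corollary}\label{c_three}
Let $p\neq2$, and let $T$ be a commuting tuple of operators on $L^p(\cl M)$,
where $\cl M$ is semi-finite.
\begin{itemize}
\item[(i)] $T$ has a dilation on a classical $L^p$-space if and only if it
satisfies the matricial Matsaev inequality relative to $\bb C$.
\item[(ii)] $T$ has a dilation on a non-commutative $L^p$-space that is finitely
representable in $\cl S_p$ if and only if it satisfies the matricial Matsaev
inequality relative to $\cl S_p$. In this case, the underlying von Neumann
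algebra can be chosen to have the QWEP.
\item[(iii)] $T$ has a dilation on some non-commutative $L^p$-space if and only
if it satisfies the matricial Matsaev inequality relative to some
non-commutative $L^p$-space.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem \ref{th_main}, together with the properties of $\tilde{\cl N}$
recalled above. Note that classical $L^p$-spaces are finitely representable in
$\ell^p$, and that $\ell^p(\cl S_p)$ is a subspace of $\cl S_p$.
\end{proof}

For a single operator on a classical space, we can now identify the exact range
of validity of the matrix-valued form of Matsaev's conjecture. Recall that an
operator $T$ on $L^p(\Omega)$ is \emph{contractively regular} if there exists a
positive contraction $T'$ such that $|Tf|\leq T'|f|$ for all $f$.

\begin{corollary}\label{c_reg}
Let $p\neq2$, and let $\Omega$ be a $\sigma$-finite measure space. The following
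are equivalent, for an operator $T$ on $L^p(\Omega)$:
\begin{itemize}
\item[(i)] $T$ satisfies the matricial Matsaev inequality relative to $\bb C$;
\item[(ii)] $\|A\otimes I+B\otimes T\|\leq\|A\otimes I+B\otimes S\|$ for all
square matrices $A$ and $B$ of the same size, where $S$ is the shift on
$\ell^p(\bb Z)$;
\item[(iii)] $T$ is contractively regular.
\end{itemize}
\end{corollary}

\begin{proof}
(i)$\Rightarrow$(ii) is trivial. If (ii) holds, Theorem \ref{th_main} with $r=1$
gives $T=Q(UJ)$, where $UJ$ and $Q^*$ are isometries between classical
$L^p$-spaces and classical $L^q$-spaces, respectively. Such isometries preserve
disjointness, and are therefore contractively regular. This property passes to
adjoints and to products, so (iii) holds. Finally, a contractively regular
operator has a dilation on a classical $L^p$-space \cite{as,crw,peller}, which
gives (iii)$\Rightarrow$(i).
\end{proof}

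\section{A norm test for approximately quantum maps}\label{s_markov}

In this section, $(\cl M,\tau)$ is a \emph{finite} von Neumann algebra, by which
we mean that $\tau$ is a normal faithful tracial state. We call $\cl M$
\emph{embeddable} if it admits a trace preserving embedding into a matricial
ultraproduct. By a theorem of E. Kirchberg \cite{kir} (see also \cite{oz}), this
is equivalent to $\cl M$ having the QWEP. Embeddability passes to subalgebras,
corners, opposite algebras, finite direct sums, tensor products and tracial
ultraproducts.

A \emph{Markov map} on $\cl M$ is a normal, unital, completely positive and trace
preserving map; it extends to a contraction on each $L^p(\cl M)$. Let
$\Phi=(\Phi_1,\dots,\Phi_d)$ be a commuting tuple of Markov maps. An
\emph{absolute dilation of order $r$} of $\Phi$ consists of a finite von Neumann
algebra $(\cl L,\tau_{\cl L})$, commuting trace preserving automorphisms
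$\alpha_1,\dots,\alpha_d$ of $\cl L$, and a unital trace preserving
*-homomorphism $\iota:\cl M\to\cl L$, such that
$$\tau_{\cl L}\big(\alpha^n(\iota(x))\,\iota(y)\big)=\tau(\Phi^n(x)y),
\qquad x,y\in\cl M,\ |n|\leq r.$$
Extending the terminology of \cite{ctt}, we call the dilation
\emph{approximately quantum} if $\cl L$ is embeddable. We write
$\Phi\otimes\id_l$ for the tuple of the maps $\Phi_i\otimes\id$ on
$\cl M\otimes M_l$.

\begin{theorem}\label{th_markov}
Let $1<p<\infty$, $p\neq2$, and $r\in\bb N\cup\{\infty\}$. The following are
equivalent, for a commuting tuple $\Phi$ of Markov maps on a finite von Neumann
algebra $\cl M$:
\begin{itemize}
\item[(i)] $\Phi$ has an approximately quantum absolute dilation of order $r$;
\item[(ii)] for all $1<t<\infty$ and $l\in\bb N$, the tuple $\Phi\otimes\id_l$ on
$L^t(\cl M\otimes M_l)$ satisfies the matricial Matsaev inequality of order $r$,
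with exponent $t$, relative to $\cl S_t$;
\item[(iii)] the tuple $\Phi\otimes\id_2$ on $L^p(\cl M\otimes M_2)$ satisfies
the matricial Matsaev inequality of order $r$ relative to $\cl S_p$.
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) The absolute dilation induces a dilation of order $r$ of
$\Phi\otimes\id_l$ on $L^t(\cl L\otimes M_l)$. The algebra $\cl L\otimes M_l$
embeds into a matricial ultraproduct. The $L^t$-norm of an element of that
ultraproduct is the limit of the normalised $L^t$-norms along any bounded
representing family. Hence $L^t(\cl L\otimes M_l)$ is finitely representable in
$\cl S_t$. Statement (ii) follows from the implication (iii)$\Rightarrow$(i) of
Theorem \ref{th_main}, whose proof is valid for every exponent.

(ii)$\Rightarrow$(iii) is trivial.

(iii)$\Rightarrow$(i) Set $\cl M_2=\cl M\otimes M_2$, with its normalised trace
$\tau$, and let $T=\Phi\otimes\id_2$. By Theorem \ref{th_main}, $T$ has a dilation
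$(U,J,Q)$ of order $r$ on $L^p(\tilde{\cl N})$, where $\tilde{\cl N}$ has the
QWEP. For $v\in\bb Z^d$, let
$$j_v=U^vJ\quad\text{and}\quad k_v=(QU^{-v})^*.$$
Then
\begin{equation}\label{eq_pair}
\sca{j_{v+n}(x),k_v(y)}=\tau(T^n(x)y),\qquad x,y\in\cl M_2,\ |n|\leq r.
\end{equation}
In particular, each pair $(j_v,k_v)$ satisfies the hypotheses of Lemma
\ref{l_rigid}.

Since $T_i(1)=1$, the unit vectors $U_iJ(1)$ and $J(1)$ are both normed by
$Q^*(1)$. By strict convexity, they coincide. Thus $j_v(1)=J(1)$ for all $v$, and
the objects $w$, $b$, $s$ and $\cl R$ of Lemma \ref{l_rigid}(ii) do not depend
on $v$. The algebra $\cl R$ is the centraliser of the normal faithful state
$\varphi=\tr(b^p\,\cdot)$ of $s\tilde{\cl N}s$. So $\varphi$ is a normal faithful
tracial state on $\cl R$, and $\cl R$ is the range of a conditional expectation
on $s\tilde{\cl N}s$. It follows that $\cl R$ has the QWEP, and is therefore
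embeddable.

Let $\rho_v:\cl M_2\to\cl R$ be the Jordan *-homomorphism associated with
$(j_v,k_v)$. Identity (\ref{eq_pair}) becomes
\begin{equation}\label{eq_corr}
\varphi\big(\rho_{v+n}(x)\rho_v(y)\big)=\tau(T^n(x)y),\qquad
x,y\in\cl M_2,\ |n|\leq r.
\end{equation}
In particular, $\rho_v$ is trace preserving.

We next replace the maps $\rho_v$ by *-homomorphisms, using $2\times2$ matrices
to separate the multiplicative and anti-multiplicative parts as in \cite{jrs}.
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices in $1\otimes M_2$; they
are fixed by each $T_i$. If $|n|=1$, then (\ref{eq_corr}) gives
$\varphi(\rho_{v+n}(\sigma_a)\rho_v(\sigma_a))=1$, and so
$\rho_{v+n}(\sigma_a)=\rho_v(\sigma_a)$. Thus $\rho_v(\sigma_a)$ does not depend
on $v$, for $a=1,2,3$. By \cite[Theorem 3.3]{sto}, there exists a projection
$z_v\in\cl R$, commuting with the range of $\rho_v$, such that $z_v\rho_v$ is
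multiplicative and $(s-z_v)\rho_v$ is anti-multiplicative. As
$\sigma_1\sigma_2\sigma_3=i1=-\sigma_3\sigma_2\sigma_1$, we have
$$2z_v-s=-i\rho_v(\sigma_1)\rho_v(\sigma_2)\rho_v(\sigma_3).$$
Hence $z_v=z$ does not depend on $v$ either. The algebra
$$\cl R_0=z\cl Rz\oplus\big((s-z)\cl R(s-z)\big)^{\rm op},$$
equipped with the trace $\varphi$, is embeddable. Each $\rho_v$ is a unital
*-homomorphism into $\cl R_0$. Since $\varphi$ is a trace, (\ref{eq_corr})
remains valid for the product of $\cl R_0$.

It remains to obtain the automorphisms. For $N\in\bb N$, let $\cl L_N$ be the
algebra of all functions from $(\bb Z/N\bb Z)^d$ to $\cl R_0$, with the normalised
product trace. Let $\alpha_{1,N},\dots,\alpha_{d,N}$ be the coordinate
translations, so that $(\alpha_N^nf)(v)=f(v+n)$. Define
$\iota_N:\cl M\to\cl L_N$ by
$$\iota_N(x)(v)=\rho_v(x\otimes1),\qquad v\in\{0,\dots,N-1\}^d.$$
This is a unital trace preserving *-homomorphism. For fixed $n$, the proportion
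of the points $v$ of this cube for which $v+n$ lies outside it tends to zero. So,
by (\ref{eq_corr}),
$$\tau_{\cl L_N}\big(\alpha_N^n(\iota_N(x))\,\iota_N(y)\big)\longrightarrow
\tau(\Phi^n(x)y),\qquad x,y\in\cl M,\ |n|\leq r.$$
The tracial ultraproduct of the triples $(\cl L_N,\alpha_N,\iota_N)$ is an
approximately quantum absolute dilation of order $r$.
\end{proof}

\begin{remark}\label{r_variants}
\rm
The proof of Theorem \ref{th_markov} gives three further statements.

(i) The tuple $\Phi$ has an absolute dilation of order $r$, of unrestricted type,
if and only if $\Phi\otimes\id_2$ satisfies (\ref{eq_M}) relative to some
non-commutative $L^p$-space. Indeed, the QWEP was used only to show that $\cl R$
is embeddable.

(ii) Commuting Markov operators on a probability space have a joint dilation to
measure preserving automorphisms if and only if they satisfy the matricial Matsaev
inequality relative to $\bb C$ for one $p\neq2$. Here $\tilde{\cl N}$ is abelian,
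so the maps $\rho_v$ are automatically multiplicative.

(iii) If the maps $\Phi_i$ fix pointwise a common unital copy of $M_2$ in
$\cl M$, then $\Phi\otimes\id_2$ can be replaced by $\Phi$ in condition (iii) of
the theorem.
\end{remark}

We now specialise to a unital quantum channel $\Phi$ on $M_N$. Recall from
\cite{hm1,ctt} that $\Phi$ is \emph{factorisable} if
$$\Phi(x)=(\id\otimes\tau_{\cl N})\big(D^*(x\otimes1)D\big),\qquad x\in M_N,$$
for a finite von Neumann algebra $\cl N$ and a unitary $D\in M_N\otimes\cl N$.
It is \emph{approximately quantum factorisable} if $\cl N$ can be chosen
embeddable.

\begin{corollary}\label{c_channel}
Let $p\neq2$. The following are equivalent, for a unital quantum channel $\Phi$
on $M_N$:
\begin{itemize}
\item[(i)] $\Phi$ is approximately quantum factorisable;
\item[(ii)] for all $m\in\bb N$ and $A,B\in M_m$,
$$\big\|A\otimes\id+B\otimes(\Phi\otimes\id_2)\big\|_{\cl B(\ell^p_m(L^p(M_{2N})))}
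\leq\|A+Bz\|_{p,\cl S_p};$$
\item[(iii)] for every $1<t<\infty$, all amplifications of $\Phi$ satisfy the
matricial Matsaev inequality with exponent $t$ relative to $\cl S_t$.
\end{itemize}
Moreover, there exists an absolutely dilatable Schur multiplier on a matrix
algebra for which (ii) fails for every $p\neq2$.
\end{corollary}

\begin{proof}
If (i) holds, then $\Phi$ has the standard absolute dilation on
$M_N\otimes\bar\bigotimes_{\bb Z}\cl N$. Its automorphism is the tensor shift,
followed by the conjugation by $D$ acting on $M_N$ and on the copy of $\cl N$
with index $0$. This algebra is embeddable, so (iii) follows from Theorem
\ref{th_markov}. The implication (iii)$\Rightarrow$(ii) is trivial.

If (ii) holds, Theorem \ref{th_markov} provides an approximately quantum absolute
dilation $(\cl L,\alpha,\iota)$ of order one. Write $\cl L=M_N\otimes\cl N$ with
$\iota(x)=x\otimes1$. By \cite[Lemma 2.1]{hm1}, there is a unitary $D\in\cl L$
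such that $\alpha(x\otimes1)=D^*(x\otimes1)D$ for all $x\in M_N$. This gives (i).

The negative answer to the Connes Embedding Problem \cite{jnvwy} yields a
factorisable Schur multiplier that is not approximately quantum; see
\cite[Theorem 3.7]{hm2} and its proof, and \cite[Section 3]{ctt}. This proves the
last assertion.
\end{proof}

The restriction $p\neq2$ cannot be removed from Corollary \ref{c_channel}, since
every Hilbert space contraction has a unitary dilation.

\section{A hierarchy for dilations on group algebras}\label{s_groups}

In Corollaries \ref{c_reg} and \ref{c_channel}, the inequalities of order one
imply those of all orders. In this section, we show that this fails on group von
Neumann algebras. We also show that the obstruction found in Theorem
\ref{th_markov} occurs for self-adjoint semigroups of Fourier multipliers.

We use the following groups, due to G. Kun and A. Thom:
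$$H={\rm EL}_3(\bb F_5[\xi_1,\xi_2,\xi_3]),\qquad
G={\rm EL}_3(\bb F_5[\xi_1^{\pm1},\xi_2^{\pm1},\xi_3^{\pm1}])\rtimes{\rm SL}_3(\bb Z).$$
Here ${\rm EL}_3$ denotes the group generated by the elementary matrices, and
${\rm SL}_3(\bb Z)$ acts on the exponents of the monomials. The group $G$ is
residually finite, as one sees by reducing the exponents and the integer matrices
modulo $N$. Hence its group von Neumann algebra $\VN(G)$ is embeddable. Let
$g_0$ be the elementary matrix with entry $\xi_1^{-1}\xi_2$ in position $(3,1)$.
It is conjugate in $G$ to an element of $H$, but does not belong to $H$.

We need the following consequence of \cite[Theorems 1.2 and 1.3]{thom} and
\cite[Theorem B and Corollary C]{alt}; see \cite[Sections 1.3 and 2]{wz} for this
pair of groups.
\begin{quote}
\emph{If $\pi$ is a homomorphism from $G$ into the unitary group of a matricial
ultraproduct, then every element of the ultraproduct that commutes with $\pi(H)$
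commutes with $\pi(g_0)$.}
\end{quote}
We denote by $\lambda_g$ the canonical unitaries of a group von Neumann algebra.

\begin{lemma}\label{l_agree}
Let $\cl L$ be embeddable, and let $\iota_0,\iota_1:\VN(G)\to\cl L$ be unital
*-homomorphisms. If $\tau_{\cl L}(\iota_1(\lambda_h)\iota_0(\lambda_h)^*)=1$ for
all $h\in H$, then $\iota_0(\lambda_{g_0})=\iota_1(\lambda_{g_0})$.
\end{lemma}

\begin{proof}
The assumption means that $\iota_0(\lambda_h)=\iota_1(\lambda_h)$ for $h\in H$.
Let $\pi(g)=\iota_0(\lambda_g)\oplus\iota_1(\lambda_g)\in M_2(\cl L)$. The unitary
that interchanges the two summands commutes with $\pi(H)$. Since $M_2(\cl L)$ is
embeddable, it commutes with $\pi(g_0)$.
\end{proof}

\begin{theorem}\label{th_groups}
Let $1<p<\infty$, $p\neq2$.
\begin{itemize}
\item[(i)] Let $(\Psi_t)_{t\geq0}$ be the self-adjoint Markov semigroup on
$\VN(G)$ given by $\Psi_t(\lambda_g)=\lambda_g$ if $g\in H$, and
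$\Psi_t(\lambda_g)=e^{-t}\lambda_g$ otherwise. For every $t>0$, the map $\Psi_t$
is absolutely dilatable, but violates the matricial Matsaev inequality of order
one relative to $\cl S_p$. In particular, it has no dilation on any Banach space
that is finitely representable in $\cl S_p$.
\item[(ii)] For every $r\in\bb N$, there exist a residually finite group $K$ and
an absolutely dilatable Markov map on $\VN(K)$ that satisfies the matricial
Matsaev inequality of order $r$ relative to $\cl S_p$, but not that of order
$r+1$. This map is independent of $p$, and has an approximately quantum absolute
dilation of order $r$ but none of order $r+1$.
\end{itemize}
\end{theorem}

\begin{proof}
The group $H$ contains a non-abelian free group, so $\VN(H)$ contains a unital
copy of $M_2$. This will allow us to use Remark \ref{r_variants}(iii).

(i) We have $\Psi_t=e^{-t}\id+(1-e^{-t})\cl E$, where $\cl E$ is the conditional
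expectation onto $\VN(H)$. As a Markov Fourier multiplier with a real symbol,
$\Psi_t$ is factorisable \cite{ric}, and hence absolutely dilatable
\cite[Theorem 4.4]{hm1}. Suppose that it satisfies the inequality of order one.
By Theorem \ref{th_markov}, it has an approximately quantum absolute dilation
$(\cl L,\alpha,\iota)$ of order one. Lemma \ref{l_agree} applies to $\iota$ and
$\alpha\circ\iota$, and yields
$$e^{-t}=\tau_{\cl L}\big(\alpha(\iota(\lambda_{g_0}))\,\iota(\lambda_{g_0})^*\big)=1,$$
a contradiction. The last assertion follows from Theorem \ref{th_main}.

(ii) Let $K=G\times H^r\subseteq G^{r+1}$, and let $\sigma$ be the automorphism
of $G^{r+1}$ that shifts the coordinates cyclically. Let $\Phi$ be the conditional
expectation from $\VN(K)$ onto $\VN(H^{r+1})$, followed by the automorphism of
$\VN(H^{r+1})$ induced by $\sigma$. It fixes the diagonal copy of $\VN(H)$
pointwise.

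If $\gamma\in K$ and $1\leq n\leq r$, then $\sigma^n(\gamma)\in K$ if and only if
$\gamma\in H^{r+1}$. Thus the inclusion of $\VN(K)$ into $\VN(G^{r+1})$, together
with the automorphism induced by $\sigma$, is an approximately quantum absolute
dilation of $\Phi$ of order $r$. In particular, $\Phi$ is factorisable, and hence
absolutely dilatable.

On the other hand, $\Phi^{r+1}$ is the conditional expectation onto
$\VN(H^{r+1})$. Suppose that $(\cl L,\alpha,\iota)$ is an approximately quantum
absolute dilation of order $r+1$. Let $\iota_0$ and $\iota_1$ be the restrictions
of $\iota$ and $\alpha^{r+1}\circ\iota$ to the von Neumann algebra of the first
factor $G$. Then
$$\tau_{\cl L}\big(\iota_1(\lambda_g)\iota_0(\lambda_g)^*\big)=1_H(g),\qquad g\in G,$$
which contradicts Lemma \ref{l_agree}. The assertions about the inequalities now
follow from Theorem \ref{th_markov} and Remark \ref{r_variants}(iii).
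\end{proof}

\end{document}
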